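\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\F}{\mathscr F}
\newcommand{\K}{\mathscr K}
\newcommand{\M}{\mathscr M}
\newcommand{\V}{\mathscr V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Maximal left and right ideals of operators]{Finite generation of maximal left and right ideals of operators on separable Banach spaces}
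\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dales, Kania, Kochanek, Koszmider and Laustsen posed two questions about the algebra $\B(E)$ of operators on an infinite-dimensional Banach space:
\begin{enumerate}
\item[(I)] Must some maximal left ideal fail to be finitely generated?
\item[(II)] Is each finitely-generated maximal left ideal the annihilator of a vector?
\end{enumerate}
We prove that: (i) there is a space $E$ with a shrinking basis such that every maximal left ideal \emph{and} every maximal right ideal of $\B(E)$ is generated by two operators; (ii) Question~(II) has a positive answer for every separable $C(K)$-space.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}
\noindent
Let $E$ be an infinite-dimensional complex Banach space. Throughout, ideals of $\B(E)$ are generated in the algebraic sense, with no closure taken. The operators which annihilate a given non-zero vector form a singly-generated maximal left ideal, and such ideals are called \emph{fixed}. Dales, Kania, Kochanek, Koszmider and Laustsen~\cite{DKKKL} studied the following questions.
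\begin{enumerate}
\item[(I)] Must some maximal left ideal of $\B(E)$ fail to be finitely generated?
\item[(II)] Are the fixed ideals the only finitely-generated maximal left ideals of $\B(E)$?
\end{enumerate}

They answered (I) positively for many spaces, among them the separable spaces with an unconditional Schauder decomposition, and suggested that the answer might always be positive. They answered (II) positively for six classes of spaces \cite[Theorem~1.4]{DKKKL}, and negatively for the direct sum of $\ell_\infty$ and the Argyros--Haydon space. Kania and Laustsen~\cite{KL} later found a separable counterexample to~(II). In both counterexamples, one non-fixed maximal left ideal is finitely generated and another is not.

Our main result answers (I) negatively. It does so for a separable space, with a uniform bound on the number of generators, and for left and right ideals simultaneously.

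\begin{theorem}\label{main}
There is an infinite-dimensional Banach space $E$ with a shrinking Schauder basis such that $\B(E)$ is separable, and every maximal left ideal and every maximal right ideal of $\B(E)$ is generated by two operators.
\end{theorem}

One generator is not enough for this space. We do not determine whether it can be enough for some other space; see Remark~\ref{last}.

Question (II) was left open in~\cite{DKKKL} for the separable $C(K)$-spaces not isomorphic to $c_0$, in particular for $C[0,1]$. We settle this case in the stronger form asked for in \cite[Remark~6.6]{DKKKL}. Here $\F(E)$ is the ideal of finite-rank operators.

\begin{theorem}\label{CK}
Let $K$ be a compact metric space. Then no proper, closed, finitely-generated left ideal of $\B(C(K))$ contains $\F(C(K))$. Consequently every finitely-generated maximal left ideal of $\B(C(K))$ is fixed.
\end{theorem}

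We prove Theorem~\ref{CK} in Section~\ref{secCK}. The proof of Theorem~\ref{main} has three parts. Section~\ref{secB} produces a graded Banach algebra $B$ whose radical has codimension one and is generated by two elements on each side. Section~\ref{secX} associates with a countable system of graded spaces a Banach space whose operators are, up to compact perturbations, the operators that commute with the system. Section~\ref{secproof} applies this to a system of $B$-modules.

Let us finally place these results in context. Question~(I) is a case of the conjecture of Dales and \.Zelazko~\cite{DZ} that a unital Banach algebra is finite-dimensional if all its maximal left ideals are finitely generated. This holds for commutative algebras~\cite{FT} and for $C^*$-algebras~\cite{BK}; see~\cite{White} for further cases. Theorem~\ref{main} shows that it fails for separable primitive algebras, even if the hypothesis is imposed on both sides.

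Section~\ref{secX} follows the method of Argyros and Haydon~\cite{AH}, which rests on the Bourgain--Delbaen construction~\cite{BD}. The rapidly increasing sequences, the splitting by weights and the coding are their ideas. Vector-valued versions of the construction appear in~\cite{Zis,LS}, and prescribed algebras of shifts in~\cite{GM,Tar}. The closest result to ours is that of Liu and Shen~\cite{LS}, who realize a large class of dual Banach algebras as Calkin algebras. Identifying the Calkin algebra is not sufficient here, because the compact operators must also factor through the generators. The algebra $B$ is an analytic relative of Golod's nil algebras~\cite{Golod}, and its construction uses the antisymmetrization familiar from polynomial identities.

\section{Preliminaries}
\noindent
Operators are bounded and linear, and $\K(E)$ denotes the compact operators on $E$. We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. In Sections~\ref{secB}--\ref{secproof}, intervals are intervals of integers. The following is a variant of \cite[Theorem~1.1]{DKKKL}.

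\begin{lemma}\label{dich}
Let $E$ have a Schauder basis. Then each maximal left or right ideal of $\B(E)$ is singly generated or contains $\K(E)$.
\end{lemma}
\begin{proof}
A maximal left ideal is closed. Hence, if it does not contain $\K(E)$, it omits a rank-one operator $R$. It is then complementary to the minimal left ideal $\B(E)R$, and so it is generated by an idempotent. For right ideals, use $R\B(E)$.
\end{proof}

A \emph{graded space} is an algebraic direct sum $V=\bigoplus_{n\in\Z}V_n$ of finite-dimensional normed spaces, with $V_n=\{0\}$ for all sufficiently negative~$n$. Its norm is $\|v\|=\max_n\|v_n\|$. The \emph{shift} $V[k]$ is given by $V[k]_{n+k}=V_n$, and the \emph{sum} $V\oplus U$ by $(V\oplus U)_n=V_n\oplus_1U_n$. An operator $\theta\colon V\to U$ is \emph{homogeneous of degree $k$} if $\theta V_n\subseteq U_{n+k}$ for each~$n$. For an interval $I$, we write $P_I$ for the projection onto the degrees in~$I$; the symbols $P_{\le n}$, $P_{>n}$ and so on have the obvious meanings.

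\section{Separable $C(K)$-spaces: the proof of Theorem~\ref{CK}}\label{secCK}
\noindent
Set $E=C(K)$. Let $\mathscr L$ be a closed left ideal which contains $\F(E)$ and is generated by $T_1,\dots,T_n$, and put $\Psi=(T_1,\dots,T_n)\colon E\to E^n$. By the open mapping theorem, there is a constant $C$ such that each $T\in\mathscr L$ has the form $Y\Psi$ with $\|Y\|\le C\|T\|$. Let $D$ be the closed ball of radius $C$ in $(E^n)^*$. In the weak$^*$ topology, $D$ is affinely homeomorphic to a compact convex subset of $\ell_2$.

A \emph{lifting} on a closed set $H\subseteq K$ is a weak$^*$-continuous map $s\colon H\to(E^n)^*$ with $\Psi^*s(k)=\delta_k$ for $k\in H$. Equivalently, it is an operator $Y\colon E^n\to C(H)$ such that $Y\Psi$ is the restriction map $R_H$. (For this view of extension problems, see~\cite{Zip}.) We must find a lifting on~$K$.

\begin{lemma}\label{countable}
Every non-empty, countable, closed set $H\subseteq K$ has a $D$-valued lifting.
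\end{lemma}
\begin{proof}
First, if a closed set $H$ has a lifting, then it has a $D$-valued one. Indeed, the Borsuk--Dugundji theorem~\cite{Dug} gives a norm-one operator $u\colon C(H)\to C(K)$ with $R_Hu=I$. Then $uR_H\in\mathscr L$, so $uR_H=Y\Psi$ with $\|Y\|\le C$, and we take $R_HY$. Singletons have liftings because $\F(E)\subseteq\mathscr L$.

Now let $H$ be countable, and hence zero-dimensional. Let $O$ be the set of points of $H$ with a relatively clopen neighbourhood that has a lifting. Each compact subset of $O$ has a lifting, by pasting, so it suffices to show that $O=H$. Otherwise $H\setminus O$ has an isolated point $h$. Choose a relatively clopen neighbourhood $H'$ of $h$ with $H'\setminus\{h\}\subseteq O$. Partitioning $H'\setminus\{h\}$ into compact, relatively open sets, we obtain a map $s\colon H'\to D$ which satisfies $\Psi^*s(k)=\delta_k$ and is continuous except perhaps at~$h$.

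We correct $s$ as in Veech's proof of Sobczyk's theorem~\cite{Veech}. As $k\to h$, every cluster point of $s(k)-s(h)$ lies in the compact set $2D\cap\ker\Psi^*$. Hence there is a locally constant map $t\colon H'\setminus\{h\}\to2D\cap\ker\Psi^*$ such that $s(k)-s(h)-t(k)\to0$ as $k\to h$. With $t(h)=0$, the map $s-t$ is a lifting on $H'$. Thus $h\in O$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CK}]
For a countable closed set $H\ni k$, let $\Phi_H(k)$ be the closure of the set of values at $k$ of the $D$-valued liftings on $H$. These sets are non-empty, compact and convex, and they decrease as $H$ increases. Hence their intersection $\Phi(k)$ is non-empty, compact and convex, and $\Psi^*\Phi(k)=\{\delta_k\}$.

We claim that $\Phi$ is lower semicontinuous. Otherwise there are $\mu\in\Phi(k)$, a closed neighbourhood $W$ of $\mu$ in $D$, and points $k_j\to k$ with $\Phi(k_j)\cap W=\emptyset$. By compactness, $\Phi_{H_j}(k_j)\cap W=\emptyset$ for some countable closed $H_j\ni k_j$. By pasting, $\Phi_{H_j}(k_j)$ is unchanged if we replace $H_j$ with a relatively clopen neighbourhood of $k_j$, so we may suppose that $\operatorname{diam}H_j\to0$. Then $H=\{k\}\cup\bigcup_jH_j$ is countable and closed. Some $D$-valued lifting $s$ on $H$ maps $k$ into the interior of $W$. Hence $s(k_j)\in\Phi_{H_j}(k_j)\cap W$ for large $j$, which is absurd.

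Michael's theorem~\cite{Mic} states that a lower semicontinuous map from a paracompact space to the non-empty, closed, convex subsets of a Banach space has a continuous selection. A continuous selection of $\Phi$ is a lifting on $K$, and so $I\in\mathscr L$. The final clause follows because non-fixed maximal left ideals are closed and contain $\F(E)$ \cite[Theorem~1.1]{DKKKL}.
\end{proof}

\section{A graded Banach algebra with a finitely-generated radical}\label{secB}
\noindent
The aim of this section is the following result.

\begin{theorem}\label{thmB}
There is a unital Banach algebra $B=(\bigoplus_{n\ge0}B_n)_{\ell_1}$, where each $B_n$ is a finite-dimensional $\ell_1$-space, $B_mB_n\subseteq B_{m+n}$, $B_0=\C1$, and $B_1$ has a basis $\{a,b\}$, such that:
\begin{enumerate}
\item[(i)] every element of $J=(\bigoplus_{n\ge1}B_n)_{\ell_1}$ is quasinilpotent;
\item[(ii)] each standard unit vector of $B_{n+1}$ can be written both as $yc$ and as $\tilde c\tilde y$, where $c,\tilde c\in\{a,b\}$ and $y,\tilde y\in B_n$ have norm at most~$1$;
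\item[(iii)] there are contractions $\rho_a,\rho_b$ on $B$, vanishing on $B_0$ and mapping $B_{n+1}$ into $B_n$, with $\rho_a(ax)+\rho_b(bx)=x$ for $x\in B$.
\end{enumerate}
\end{theorem}

We begin by defining integers $L_k$ and sets $H_k$ of words in the letters $a,b$. Let $L_0=1$. Given $L=L_{k-1}$, put
\begin{equation}\label{par}
\lambda=kL,\qquad \nu=2^\lambda,\qquad \ell=\lambda^2 .
\end{equation}
Let $v_1,\dots,v_\nu$ be the products of $\lambda$ factors from $\{ab,bb\}$, and call the words $c_i=v_iv_i$ \emph{codes}. The set $H_k$ consists of the words
\[
h_\pi=b^\ell c_{\pi(1)}b^\ell c_{\pi(2)}\cdots b^\ell c_{\pi(\nu)}b^\ell\,aab,
\]
where $\pi$ is a permutation, and we put $\sgn h_\pi=\sgn\pi$. These words have length $r_k-1$, where $r_k=(\nu+1)\ell+4\lambda\nu+4$. Set $L_k=r_kL$. Each $h_\pi$ begins and ends with $b$, and contains $aa$ only in the displayed position, which we call the \emph{marker}.

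The \emph{cells of level $k$} are the sets $\{jL_k+iL_{k-1}:0<i<r_k\}$ for $j\in\N_0$. The cells of all levels partition~$\N$. A sequence $\alpha\colon\N\to\{a,b\}$ is \emph{admissible} if it spells a word of $H_k$ on each cell of level $k$, for every~$k$. A word $w$ is \emph{admissible} if it has an \emph{occurrence} $(\alpha,I)$; that is, $w=\alpha|_I$ for an admissible $\alpha$ and a finite interval~$I$.

For admissible sequences, write $\alpha\sim_I\beta$ if $\alpha$ and $\beta$ agree outside $I$ and on every cell that has a point beyond $\max I$. In this case put $\eps(\alpha,\beta)=\prod_D\sgn(\alpha|_D)\sgn(\beta|_D)$, the product being over the cells~$D$.

\begin{lemma}\label{rigid}
Let $\alpha\sim_I\beta$, and let $(\alpha',I')$ be an occurrence of $\alpha|_I$. Obtain $\beta'$ from $\alpha'$ by writing $\beta|_I$ on $I'$. Then $\beta'$ is admissible, $\alpha'\sim_{I'}\beta'$, and $\eps(\alpha',\beta')=\eps(\alpha,\beta)$.
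\end{lemma}
\begin{proof}
Write $I'=I+t$. We claim that $L_k$ divides $t$ whenever $I$ contains the marker of a cell of level $k$. If $k\ge2$, a whole cell of level $k-1$ lies between the two marker positions, so $L_{k-1}$ divides $t$ by induction; for $k=1$ this is trivial. The sequence $(\alpha'(iL_{k-1}))_{i\ge1}$ consists of words of $H_k$ separated by single letters, so it contains $aa$ only at the markers. The claim follows.

Suppose that $\alpha$ and $\beta$ differ on a cell $D$ of level $k$. Then $I\cap D$ is a final segment of $D$ containing the marker, so $D+t$ is a cell of level $k$. On $D$, the sequences $\alpha,\beta$ spell words $pv,p\tilde v$; on $D+t$, the sequences $\alpha',\beta'$ spell $\tilde pv,\tilde p\tilde v$. It suffices to prove that $\tilde p\tilde v\in H_k$ and that the signs of these four words have product~$1$.

The cut between $p$ and $v$ splits at most one code, and one side of the cut contains a complete half of that code. Hence there is an $i$ such that the prefix of a word $h_\pi$ before the cut determines $\pi$ on $[1,i]$, and the suffix determines $\pi$ on $(i,\nu]$. If $pv=h_\pi$, then $\tilde pv=h_{\pi\pi_1}$ and $p\tilde v=h_{\pi\pi_2}$ for permutations $\pi_1$ of $[1,i]$ and $\pi_2$ of $(i,\nu]$. Then $\tilde p\tilde v=h_{\pi\pi_1\pi_2}$. To check this at a split code, note that if it is the $i$th, then $v$ and $\tilde v$ contain the same part of it, and if it is the $(i+1)$st, then $p$ and $\tilde p$ do.
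\end{proof}

Write $w\sim w'$ if $w=\alpha|_I$ and $w'=\beta|_I$ with $\alpha\sim_I\beta$, and put $\eps(w,w')=\eps(\alpha,\beta)$. By Lemma~\ref{rigid}, this sign is well defined, $\sim$ is an equivalence relation on the admissible words, and $\eps(w,w')\eps(w',w'')=\eps(w,w'')$. Moreover:
\begin{enumerate}
\item[(W1)] if $w\sim w'$ and $uwv$ is admissible, then $uwv\sim uw'v$, with the same sign;
\item[(W2)] if $uw\sim uw'$, then $w\sim w'$;
\item[(W3)] if $w$ is admissible, then so is $aw$ or $bw$.
\end{enumerate}
Here (W1) follows from the lemma and (W2) from the definition. For (W3), copy an occurrence of $w$ from $[1,L_k)$ to $(L_k,2L_k)$ for a large~$k$.

By (W1), the inadmissible words and the elements $w-\eps(w,w')w'$ for $w\sim w'$ span a two-sided ideal of the free unital algebra $\C\langle a,b\rangle$. Let $G=\bigoplus_{n\ge0}G_n$ be the quotient, graded by length. One word from each equivalence class gives a basis of $G$, and a product of basis words is zero or $\pm$ a basis word. The letters $a$ and $b$ are inequivalent. If $f(w)$ denotes the coefficient of $w$ in $f\in\C\langle a,b\rangle$, then the image of $f$ in $G$ has coefficient $\sum_{w\sim w_0}\eps(w,w_0)f(w)$ at the basis word~$w_0$.

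Let $M(n)$ be the largest $m$ such that, for some $x\in\bigoplus_{i\ge1}G_i$, the power $x^m$ has a non-zero component of degree at most $n$. Clearly $M(n)\le n$.

\begin{proposition}\label{density}
$M(n)/n\to0$ as $n\to\infty$.
\end{proposition}
\begin{proof}
Let $\delta=\limsup M(n)/n$. Fix $k$, and use the notation~\eqref{par}. Suppose that $x^m$ has a non-zero coefficient at a basis word of length at most $n$, with occurrence $(\alpha_0,I)$, where $I=(p,p']$. Lift $x$ to $f\in\C\langle a,b\rangle$, and let $\mathcal X$ be the $\sim_I$-class of $\alpha_0$. By Lemma~\ref{rigid}, the coefficient equals
\begin{equation}\label{coef}
\sum_{p=u_0<\dots<u_m=p'}\ \sum_{\alpha\in\mathcal X}\eps(\alpha,\alpha_0)\prod_{i=1}^mf(\alpha|_{(u_{i-1},u_i]}).
\end{equation}
We call the points $u_i$ \emph{cuts}.

A \emph{block} is an interval $(jL_k,(j+1)L_k]$ contained in $I$. It contains one cell of level $k$, whose runs $b^\ell$ span intervals $\Gamma_0,\dots,\Gamma_\nu$ of $(\ell-1)L+1$ points each. We call these intervals \emph{gaps}. The \emph{skeleton} of a set of cuts records the set $S$ consisting of $p$, $p'$ and the first and last cut in each gap. It also records the number $m_Q$ of factors in each interval $Q=(u,u']$ between consecutive points of $S$. The terms of~\eqref{coef} with a given skeleton add up to
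\begin{equation}\label{skel}
\sum_{\alpha\in\mathcal X}\eps(\alpha,\alpha_0)\prod_QF_Q(\alpha|_Q).
\end{equation}
Here $F_Q=f^{m_Q}$ if $u,u'$ lie in the same gap; otherwise $F_Q$ is the corresponding sum over the factorizations whose interior cuts avoid the gaps. Fix a skeleton for which~\eqref{skel} is non-zero.

\emph{Claim 1. Each gap contains at most $M(\ell L)+1$ cuts.} Let $Q$ run from the first to the last cut of a gap, and split $\mathcal X$ into $\sim_Q$-classes. On each class the other factors are constant, while the signed sum of $f^{m_Q}(\alpha|_Q)$ is $\pm$ a coefficient of $x^{m_Q}$ of degree $|Q|$. Hence $m_Q\le M(\ell L)$.

\emph{Claim 2. In each block, there are at most $T=5\lambda L(\ell L)^24^L$ indices $i$ such that both $\Gamma_{i-1}$ and $\Gamma_i$ contain cuts.} For such an $i$, let $Q_i$ run from the last cut in $\Gamma_{i-1}$ to the first cut in $\Gamma_i$; then $m_{Q_i}\le5\lambda L$. Call the intervals $(tL,(t+1)L)$ \emph{segments}. Each is a union of cells of level less than $k$. Split $\mathcal X$ into parts by prescribing $\alpha$ on every segment that meets $S$, and fix one part. The \emph{type} of $i$ consists of the positions of the two endpoints of $Q_i$ in their gaps, the number $m_{Q_i}$, and the words on the segments, if any, that contain these endpoints. There are at most $T$ types.

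If the claim fails, then two indices $i\ne i'$ have the same type. In this case $Q_{i'}$ is a translate of $Q_i$ by a multiple of $L$, and $F_{Q_i}=F_{Q_{i'}}$. Interchange the words that $\alpha$ spells on $Q_i$ and $Q_{i'}$. This leaves every segment meeting $S$ unchanged, permutes the contents of other segments of the block, and transposes two codes in its cell of level $k$. No other cell is affected. We thus have an involution of our part of $\mathcal X$ which preserves $\prod_QF_Q$ and reverses the sign. Every part therefore contributes zero to~\eqref{skel}, a contradiction.

If $g$ gaps of a block contain cuts, then Claim~2 gives $\nu-2(\nu+1-g)\le T$. At most $(4\lambda\nu+\nu+5)L$ points of the block lie outside its gaps. Hence a block contains at most
\[
C_k=\tfrac12(\nu+T+2)(M(\ell L)+1)+(4\lambda\nu+\nu+5)L
\]
cuts. It follows that $M(n)\le nC_k/L_k+2L_k$, so that $\delta\le C_k/L_k$. Now let $k\to\infty$. We have $L_k\ge\nu\ell L$, $\lambda/\ell\to0$, and $T/\nu\le5\lambda^84^{\lambda/k}2^{-\lambda}\to0$. Hence $\delta\le\delta/2$, and so $\delta=0$.
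\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Choose integers $K_i\ge4^i(M(K_i)+1)$ for $i\in\N$, and set
\[
\omega(n)=\exp\Bigl(\sum_{i\ge1}2^{-i}\min(n,K_i)\Bigr).
\]
This weight is increasing and submultiplicative, and
\[
\omega(n+n')\le\exp(-2^{-i}K_i)\,\omega(n)\omega(n')\qquad(n,n'\ge K_i).
\]
Let $B$ be the completion of $G$ in the $\ell_1$-norm which gives a basis word of length $n$ the norm $\omega(n)$.

(i). Let $x\in J$ and $m=M(K_i)+1$. Then $x^m$ is supported in degrees exceeding $K_i$, so its spectral radius is at most $\exp(-2^{-i}K_i)\|x\|^m$. Hence the spectral radius of $x$ is at most $\exp(-2^i)\|x\|$, for every~$i$.

(ii). Remove the last or the first letter of a basis word.

(iii). For each basis word $w$, use (W3) to choose a letter $c(w)$ with $c(w)w\ne0$. For a fixed letter $c$, the non-zero products $cw$ are, up to sign, distinct basis words by (W2). Put $\rho_c(cw)=w$ when $c=c(w)$, and let $\rho_c$ vanish on the remaining basis words.
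\end{proof}

\section{Banach spaces with prescribed operators}\label{secX}
\noindent
A \emph{system} is a non-empty, countable set $\V$ of non-zero graded spaces, closed under shifts and sums, together with a countable set of homogeneous operators between them, called \emph{arrows}. We require that identity operators and the inclusions of $V$ and $U$ in $V\oplus U$ be arrows. We also require that an arrow remain one when it is multiplied by a rational number, or when its domain or codomain is shifted.

A \emph{natural family of degree $k$} consists of operators $\Theta_V\colon V\to V$ of degree $k$, for $V\in\V$, such that $\|\Theta\|=\sup_V\|\Theta_V\|<\infty$ and $\Theta_U\theta=\theta\Theta_V$ for every arrow $\theta\colon V\to U$. These families form a Banach space $\A_k$, and $\A=(\bigoplus_{k\in\Z}\A_k)_{\ell_1}$ is a unital Banach algebra.

\begin{theorem}\label{real}
For every system, there are a sequence $(V_\gamma)_{\gamma\in\N}$ in $\V$ and a completion $X$ of $X_{00}=\bigoplus_\gamma V_\gamma$ with the following properties, where $Z_n=(\bigoplus_\gamma V_{\gamma,n})_{\ell_\infty}$ and $Z=(\bigoplus_nZ_n)_{\ell_\infty}$.
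\begin{enumerate}
\item[(i)] The spaces $\bigoplus_\gamma V_{\gamma,n}$, $n\in\N$, form a shrinking finite-dimensional decomposition of $X$, and are $2$-isomorphic to the spaces $Z_n$.
\item[(ii)] There is a linear isometry $e\colon X\to Z$. For $q\in\N$ and $z\in Z$, there is a unique $i_qz\in P_{\le q}X$ such that $ei_qz$ and $z$ agree in all degrees up to $q$; moreover, $\|i_q\|\le2$.
\item[(iii)] The coordinatewise actions of natural families on $X_{00}$ and $Z$ extend to actions of $\A$ on $X$ and $Z$, which $e$ intertwines.
\item[(iv)] $\B(X)=\A\oplus\K(X)$.
\end{enumerate}
\end{theorem}

\subsection*{The construction}
Put $m_1=4$, $m_{j+1}=m_j^2$, $N_0=1$ and
\[
N_j=m_j^2(6N_{j-1})^{2^j+1}\qquad(j\in\N).
\]
Fix an injection $\sigma$ from the pairs $(j,\xi)$, with $j$ odd and $\xi\in\N_0$, into the even positive integers, such that $m_{\sigma(j,\xi)}\ge N_j^2$.

We call the indices $\gamma\in\N$ \emph{nodes}, and write $d_\gamma\colon X_{00}\to V_\gamma$ for the coordinate projection. By recursion we shall define $V_\gamma$, a \emph{weight} $w(\gamma)\in\N_0$, an integer $\tau(\gamma)$, and a linear map $e_\gamma\colon X_{00}\to V_\gamma$ which vanishes on $V_\eta$ for $\eta>\gamma$. By convention, $V_0=\{0\}$, $e_0=0$, and $0$ has \emph{age}~$0$.

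A \emph{test} with \emph{offset} $h\in\Z$ is a map $\phi\colon X_{00}\to U\in\V$, given together with a representation
\begin{equation}\label{test}
(\phi x)_n=\sum_i(\theta_ie_{\eta_i}P_{>n+h}x)_n ,
\end{equation}
where the $\theta_i\colon V_{\eta_i}\to U$ are finitely many arrows with $\sum_i\|\theta_i\|\le1$. Replacing $U$ with $U[k]$ changes the offset to $h-k$.

Each node $\gamma$ is assigned a \emph{datum} of one of the following two kinds, involving only earlier nodes. We write $\tau=\tau(\gamma)$.
\begin{enumerate}
\item[(1)] A space $U\in\V$. Then $V_\gamma=U[\tau]$, $w(\gamma)=0$ and $e_\gamma=d_\gamma$. We call $\gamma$ a \emph{free node of type~$U$}.
\item[(2)] A triple $(j,\xi,\phi)$. Here $j\in\N$; either $\xi=0$, or $\xi$ has weight $j$ and age less than $N_j$; and $\phi\colon X_{00}\to U$ is a test with offset $h\ge0$. If $j$ is odd, we require that~\eqref{test} involve a single node $\eta$, that $w(\eta)=\sigma(j,\xi)$, and that $\phi$ equal $e_\eta$ followed by a shift. Then $\gamma$ has weight $j$, its age exceeds that of $\xi$ by one, $V_\gamma=(V_\xi\oplus U)[\tau]$, and
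\[
(e_\gamma x)_{n+\tau}=(d_\gamma x)_{n+\tau}+\bigl((e_\xi x)_n,\ m_j^{-1}(\phi x)_n\bigr).
\]
\end{enumerate}
We choose $\tau\ge\gamma$ so large that
\begin{equation}\label{tau}
V_{\gamma,n}=\{0\}\qquad\bigl(n\le\gamma+\max_{\eta<\gamma}\tau(\eta)\bigr),
\end{equation}
and, in case (2), so that $\tau+\deg\theta_i\ge1$ for each arrow in~\eqref{test}. Only countably many data are available at each stage. We can therefore arrange that \emph{every datum that becomes available is used for infinitely many nodes}.

Put $ex=(e_\gamma x)_\gamma$. Each $Z_n$ is finite-dimensional by~\eqref{tau}, and $(ex)_n-x_n$ depends only on $P_{<n}x$. Hence $x\mapsto((ex)_n)_{n\le q}$ is a bijection of $P_{\le q}X_{00}$ onto $\bigoplus_{n\le q}Z_n$. Define
\[
|x|_q=\max_{n\le q}\|(ex)_n\|,\qquad\|x\|=\sup_q|x|_q,\qquad\|x\|_j=\sup_{w(\gamma)=j}\|e_\gamma x\|.
\]

\begin{lemma}\label{bd}
Let $x\in P_{\le q}X_{00}$.
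\begin{enumerate}
\item[(i)] $\|x\|\le2|x|_q$.
\item[(ii)] If $j\ge1$ and $(e_\eta x)_n=0$ whenever $n\le q$ and $w(\eta)=j$, then $\|x\|_j\le3\|x\|/m_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n>q$, let $\gamma$ have datum $(j,\xi,\phi)$, and put $p=n-\tau(\gamma)$. Then $(e_\gamma x)_n=((e_\xi x)_p,m_j^{-1}(\phi x)_p)$, and the second coordinate vanishes if $p\ge q$. Free nodes contribute nothing in degree~$n$.

(i). We prove that $|x|_n\le2|x|_q$ by induction on $n$, for all $x$ and $q$ at once. The case $p\ge q$ is immediate from the induction hypothesis. If $p<q$, then $\|(e_\xi x)_p\|\le|x|_q$. The induction hypothesis for $x$ and $P_{\le p+h}x$ gives $\|(\phi x)_p\|\le|P_{>p+h}x|_{n-1}\le4|x|_q$. As $m_j\ge4$, the result follows.

(ii). By (i), $\|P_{\le q}\|\le2$ for all $q$, so every test has norm at most~$3$. If $p\le q$, then $(e_\xi x)_p=0$ and the bound follows. If $p>q$, use induction on the age.
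\end{proof}

Let $X$ be the completion of $X_{00}$. Lemma~\ref{bd} proves parts (i) and (ii) of Theorem~\ref{real}, except that the decomposition is shrinking. It also shows that $\|P_{>q}\|\le3$ and $\|P_I\|\le4$, and that $\|d_\gamma\|\le3$, because $(d_\gamma x)_n=(e_\gamma P_{\ge n}x)_n$.

A natural family $\Theta$ of degree $k$ commutes with the arrows, and satisfies $P_{>n+k}\Theta=\Theta P_{>n}$. By induction it commutes with every $e_\gamma$ and every test. This proves~(iii).

A node $\gamma$ of weight $j\ge1$ and age $a\le N_j$ has a \emph{chain} $0=\xi_0,\xi_1,\dots,\xi_a=\gamma$, where $\xi_r$ has datum $(j,\xi_{r-1},\phi_r)$. Given $p_a\in\Z$, put $p_{r-1}=p_r-\tau(\xi_r)$. Then
\begin{equation}\label{eval}
\|(e_\gamma x)_{p_a}\|\le\sum_{r=1}^a\Bigl(\|(d_{\xi_r}x)_{p_r}\|+m_j^{-1}\|(\phi_rx)_{p_{r-1}}\|\Bigr),
\end{equation}
with equality if all the terms $(d_{\xi_r}x)_{p_r}$ vanish. If $\phi_r$ has offset $h_r$ and $I_r=(p_{r-1}+h_r,p_r)$, then $(\phi_rx)_{p_{r-1}}$ depends only on $P_{I_r}x$, and has norm at most $\|P_{I_r}x\|$.

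\subsection*{Upper estimates}
A bounded sequence $(x_k)$ in $X_{00}$ is \emph{tame} if $P_{\le q}x_k=0$ eventually, for each $q$, and
\[
\sup_{j\ge1}\,m_j\limsup_k\|x_k\|_j<\infty.
\]
Sums of tame sequences are tame. A \emph{rapidly increasing sequence} (RIS) is a finite or infinite sequence of vectors $x_k\in X_{00}$ of norm at most $1$, supported on successive intervals of degrees, such that for each $j\ge1$ at most one $k$ satisfies $\|x_k\|_j>1/m_j$. By Lemma~\ref{bd}(ii),
\begin{equation}\label{fin}
\|x\|_j\le3\|x\|/m_j\quad\text{for all but finitely many }j\qquad(x\in X_{00}).
\end{equation}
Hence every tame sequence has a subsequence which is a constant multiple of a RIS.

\begin{lemma}\label{upper}
Let $x_1,\dots,x_{N_j}$ be a RIS. Put $x=\sum_kx_k$, and $x_F=\sum_{k\in F}x_k$ for intervals~$F$.
\begin{enumerate}
\item[(i)] The vector $z=m_jx/N_j$ satisfies $\|z\|\le2$, $\|d_\gamma z\|\le1/m_j$ for all $\gamma$, and $\|z\|_i\le2/\min(m_i,m_j)$ for $i\in\N\setminus\{j\}$.
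\item[(ii)] If $\|x_F\|_j\le1$ for every $F$, then $\|x\|\le2N_j/m_j^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $\|x_F\|_0\le1$, and $\|x_F\|_i\le1+|F|/m_i$ for $i\ge1$. Put $N=N_{j-1}$. In~\eqref{eval}, each $P_{I_r}x_F$ is the sum of some $x_{F_r}$ and at most two vectors of norm at most $4$. Hence
\begin{equation}\label{rec}
\|x_F\|_i\le5N+m_i^{-1}\max\sum_{r=1}^N\|x_{F_r}\|\qquad(1\le i<j),
\end{equation}
the maximum being over disjoint, possibly empty, subintervals $F_r$ of~$F$.

Suppose that $\delta\ge m_j^{-2}$ and that $\|x_F\|_i\le1+\delta|F|$ for all $i\ge j$ and all $F$. By~\eqref{rec} and induction on $l\ge0$, we have $\|x_F\|\le(6N)^l+\max(\delta,4^{-l})|F|$. Taking $l=2^j$, we obtain
\[
\|x_F\|\le\beta+\delta|F|,\qquad\text{where}\quad\beta=N_j/(6Nm_j^2).
\]
The choice $\delta=m_j^{-2}$ gives (ii), and the choice $\delta=m_j^{-1}$ gives $\|z\|\le2$. For $1\le i<j$, we now obtain from~\eqref{rec} that $\|x\|_i\le6N\beta+N_j/(m_im_j)$, so that $\|z\|_i\le2/m_i$. For $i>j$ we have $\|z\|_i\le m_j/N_j+m_j/m_i\le2/m_j$. Finally, $\|d_\gamma z\|\le3m_j/N_j\le1/m_j$.
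\end{proof}

\begin{lemma}\label{reduce}
Let $T$ be an operator from $X$ to a Banach space such that $Tx_k\to0$ for every tame sequence $(x_k)$. Then $\|TP_{>q}\|\to0$ as $q\to\infty$. In particular, the decomposition of $X$ is shrinking.
\end{lemma}
\begin{proof}
Let $(x_k)$ be bounded, with $x_k\in P_{(k,q_k]}X_{00}$. For $l\in\N$, obtain $y_k^l$ by applying $i_{q_k}$ to the part of $ex_k$ carried by the nodes of weight at most $l$. By Lemma~\ref{bd}, $(y_k^l)_k$ is tame for each $l$. Hence $Ty_k^{l_k}\to0$ if $l_k\to\infty$ sufficiently slowly. By the same lemma, $(x_k-y_k^{l_k})$ is tame. Thus $Tx_k\to0$, which proves the first clause.

Tame sequences are weakly null, since by Lemma~\ref{upper}(i) a functional cannot be bounded below by a positive constant on an infinite RIS. The first clause therefore applies to every $T\in X^*$.
\end{proof}

\subsection*{The operators on $X$}
Fix $T\in\B(X)$.

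\begin{proposition}\label{kill}
Let $(x_k)$ be tame, let $\phi_k$ be tests with offsets $h_k$, and let $n_k$ be integers with $n_k+h_k\to\infty$. If $\phi_kx_k=0$ for every $k$, then $\|(\phi_kTx_k)_{n_k}\|\to0$.
\end{proposition}
\begin{proof}
Otherwise we may suppose that $(x_k)$ is a RIS and that $\|(\phi_kTx_k)_{n_k}\|\ge\delta>0$ for all $k$. A \emph{$\delta'$-triple beyond $q$} is a triple $(y,\psi,n)$ such that $y\in P_{>q}X_{00}$, $\|y\|\le2$, $\psi$ is a test with offset $h\ge q-n$, and $\|(\psi Ty)_n\|\ge\delta'$.

We shall use the following procedure twice. Given $j,p_0\in\N$, put $\epsilon=\delta'/(4m_j)$ and $\xi_0=0$. For $r=1,\dots,N_j$ in turn, choose $q\ge2p_{r-1}$ with $2\|P_{\le p_{r-1}}TP_{>q}\|\le\epsilon$, which is possible because the decomposition is shrinking. Choose a $\delta'$-triple $(y_r,\psi_r,n)$ beyond $q$, and shift the codomain of $\psi_r$ so that $n=p_{r-1}$. The offset of $\psi_r$ is then at least $p_{r-1}$. Take a node $\xi_r$ with datum $(j,\xi_{r-1},\psi_r)$, so large that, with $p_r=p_{r-1}+\tau(\xi_r)$,
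\[
y_r=P_{<p_r}y_r,\qquad d_{\xi_r}y_r=0,\qquad\|P_{\ge p_r}Ty_r\|\le\epsilon .
\]
Put $y=\sum_ry_r$, $\eta=\xi_{N_j}$ and $p=p_{N_j}$. The vector $\sum_rP_{(p_{r-1},p_r)}Ty_r$ is within $2N_j\epsilon$ of $Ty$, and gives equality in~\eqref{eval}. Hence
\begin{equation}\label{lower}
\|(e_\eta Ty)_p\|\ge\frac{\delta'N_j}{m_j}-2N_j\epsilon=\frac{\delta'N_j}{2m_j}.
\end{equation}

\emph{Step 1: even $j$.} Run the procedure with $\delta'=\delta$, using triples $(x_k,\phi_k,n_k)$. We claim that $\|e_\eta y\|\le7N_j/m_j^2$. The argument adapts the treatment of shifts in~\cite{GM}. Put $W_r=(2p_{r-1},p_r]$, and fix $s\in\Z$. The vector $y_r$ is supported on $W_r$, and the $r$th summand of~\eqref{eval} for $(e_\eta x)_{p+s}$ depends only on $P_{W_r+s}x$.

If $W_r+s$ meets $W_{r'}$ with $r\ne r'$, then $\rho=\max(r,r')$ satisfies $p_{\rho-1}<|s|<p_\rho$. Thus $\rho$ is determined by $s$; if there is no such pair, take $\rho=1$. For $r\ne\rho$, the $r$th summand for $y-y_\rho$ equals the $r$th summand for $y_r$. This is zero because $d_{\xi_r}y_r=0$ and $\psi_ry_r=0$. The $\rho$th summand for $y-y_\rho$ is at most $3+3\|y-y_\rho\|/m_j$. By Lemma~\ref{upper}(i),
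\[
\|(e_\eta y)_{p+s}\|\le1+3+\frac3{m_j}\Bigl(\frac{2N_j}{m_j}+1\Bigr)\le\frac{7N_j}{m_j^2},
\]
as claimed.

The map $e_\eta$ is itself a test, with offset $p_0-p$. Put $z=m_jy/N_j$. For each even $j$ and each $p_0$, we have obtained a $(\delta/2)$-triple $(z,e_\eta,p)$ beyond $p_0$ such that $w(\eta)=j$, $\|e_\eta z\|\le7/m_j$, and $z$ satisfies the estimates of Lemma~\ref{upper}(i).

\emph{Step 2: odd $j$.} Run the procedure with $\delta'=\delta/2$. At stage $r$, use a triple from Step~1 whose node $\eta_r$ has weight $j_r=\sigma(j,\xi_{r-1})$. The data are then of the form required for odd weights. By~\eqref{fin}, we can take $\xi_r$ so large that $\sigma(j,\xi_r)$ exceeds $j_r$ and every $i$ with $\|y_r\|_i>6/m_i$. No such $i\ge1$ is less than $j_r$, so $(y_r/6)$ is a RIS.

Let $\gamma$ be any node of weight $j$, with chain $(\xi'_s)$, and let $\eta'_s$ be the node in the test of $\xi'_s$. For an interval $F$, \eqref{eval} gives
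\[
\|e_\gamma y_F\|\le N_j\max_r\frac1{m_{j_r}}+\frac1{m_j}\sum_{r,s}\|e_{\eta'_s}y_r\| .
\]
The first term is at most $1$. Each pair $(r,s)$ with $w(\eta'_s)\ne j_r$ contributes at most $2/N_j^2$ to the double sum. If $w(\eta'_s)=j_r$, then $\xi'_{s-1}=\xi_{r-1}$ because $\sigma$ is injective. Hence $s=r$, and the two chains agree before stage~$r$. All such pairs but the last therefore have $\eta'_s=\eta_r$, and contribute at most $7/N_j^2$ each; the last contributes at most $2$. The double sum is thus at most $5$, and $\|y_F\|_j\le6$.

Lemma~\ref{upper}(ii) now gives $\|y\|\le12N_j/m_j^2$, whereas $\|Ty\|\ge\delta N_j/(4m_j)$ by~\eqref{lower}. Hence $\|T\|\ge\delta m_j/48$ for every odd $j$, which is impossible.
\end{proof}

For a free node $\zeta$ of type $U$, let $\iota_\zeta\colon U\to V_\zeta\subseteq X$ be the shift, and put $\pi_\zeta=\iota_\zeta^{-1}e_\zeta$. This is a test of norm at most $1$, for any offset less than $\tau(\zeta)$. Suppose that $u\in U$ is supported in degrees at most $\zeta$. By~\eqref{tau}, the only coordinate of $e\iota_\zeta u$ which can be non-zero in degrees up to $\tau(\zeta)+\zeta$ is that of the node~$\zeta$. Lemma~\ref{bd} therefore gives
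\begin{equation}\label{free}
P_{\le\zeta}\iota_\zeta u=0,\qquad\|\iota_\zeta u\|\le2\|u\|,\qquad\|\iota_\zeta u\|_j\le6\|u\|/m_j\quad(j\ge1).
\end{equation}
In particular, $\iota_\zeta u\to0$ weakly as $\zeta\to\infty$.

\begin{proof}[Proof of Theorem~\ref{real}\textup{(iv)}]
For each $U\in\V$, fix a non-principal ultrafilter on the free nodes of type $U$. Taking limits along it, define a linear map $\Theta\colon U\to\prod_nU_n$ by
\[
(\Theta u)_n=\lim_\zeta(\pi_\zeta T\iota_\zeta u)_n .
\]
By~\eqref{free}, $\sup_n\|(\Theta u)_n\|\le2\|T\|\|u\|$. We claim that
\begin{equation}\label{comp}
\|(\phi_kTx_k-\Theta\phi_kx_k)_{n_k}\|\to0
\end{equation}
whenever $(x_k)$ is tame, the $\phi_k\colon X_{00}\to U_k$ are tests with offsets $h_k$, and $n_k+h_k\to\infty$.

Put $u_k=\phi_kx_k$. We can choose a free node $\zeta_k\ge k$ of type $U_k$ such that~\eqref{free} holds for $z_k=\iota_{\zeta_k}u_k$, such that $\tau(\zeta_k)>h_k$, $\phi_kz_k=0$ and $\pi_{\zeta_k}x_k=0$, and such that each of
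\[
(\phi_kTz_k)_{n_k},\qquad(\pi_{\zeta_k}Tx_k)_{n_k},\qquad(\pi_{\zeta_k}Tz_k-\Theta u_k)_{n_k}
\]
has norm less than $1/k$. Then $(x_k+z_k)$ is tame, and $\frac12(\phi_k-\pi_{\zeta_k})$ is a test with offset $h_k$ which annihilates $x_k+z_k$. Proposition~\ref{kill} gives~\eqref{comp}.

Let $\theta\colon V\to U$ be an arrow, let $v\in V$, and let $n\in\Z$. Choose free nodes $\zeta_k\to\infty$ of type $V$ along which the limit defining $(\Theta v)_{n-\deg\theta}$ is attained. For a small rational $c>0$, the maps $c\theta\pi_{\zeta_k}$ are tests with offsets tending to infinity. Applying~\eqref{comp} to these tests, with $x_k=\iota_{\zeta_k}v$ and $n_k=n$, we obtain $(\theta\Theta v)_n=(\Theta\theta v)_n$. Thus $\Theta$ commutes with the arrows, and the formula $\Theta^kv=(\Theta v)_{n+k}$ for $v\in V_n$ defines $\Theta^k\in\A_k$.

For finitely many $k$, choose a unit vector $v^k$ in a single degree of some $V^k\in\V$, with $\|\Theta^kv^k\|$ close to $\|\Theta^k\|$. After a shift, $v^k$ has degree $-k$. Then $v=\sum_kv^k$ is a unit vector in $\bigoplus_kV^k$, and $\|(\Theta v)_0\|=\sum_k\|\Theta^kv^k\|$. Hence $\sum_k\|\Theta^k\|\le2\|T\|$, so that $\sum_k\Theta^k\in\A$.

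Put $S=T-\sum_k\Theta^k$, and let $(x_k)$ be tame. Since $(Sx_k)$ is weakly null, there are $q_k\to\infty$ with $P_{\le q_k}Sx_k\to0$. Choose $\eta_k$ and $n_k$ such that $\|(e_{\eta_k}P_{>q_k}Sx_k)_{n_k}\|\ge\frac12\|P_{>q_k}Sx_k\|$. The left-hand side is $\|(\phi_kSx_k)_{n_k}\|$ for a test $\phi_k$ with offset $q_k-n_k$, so it tends to $0$ by~\eqref{comp}. Hence $Sx_k\to0$, and $S$ is compact by Lemma~\ref{reduce}.

Finally, if $A\in\A$ acts compactly on $X$, then $Au=\pi_\zeta A\iota_\zeta u\to0$ as $\zeta\to\infty$, for each $u\in U\in\V$. Hence $A=0$.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{secproof}
\noindent
Let $B$ be the algebra of Theorem~\ref{thmB}. A \emph{representation} is a graded space $V=V'\oplus V''$ equipped with the following homogeneous operators.
\begin{itemize}
\item For $x\in B_i$, an operator $x'$ of degree $i$ on $V'$ and an operator $x''$ of degree $-i$ on $V''$. Both depend linearly on $x$ and have norm at most $\|x\|$. They satisfy $(xy)'=x'y'$ and $(xy)''=y''x''$, and $1'$, $1''$ are the identities on $V'$, $V''$.
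\item Contractions $s_+,s_-\colon V''\to V'$ of degrees $+1$ and $-1$.
\end{itemize}
We extend each of these by zero to all of $V$. A \emph{morphism} is a homogeneous operator which commutes with them. The \emph{monomials} are
\[
x',\qquad y'',\qquad x's_+y'',\qquad x's_-y'',
\]
where $x$ and $y$ run through the standard unit vectors of~$B$. They act as homogeneous contractions on every representation.

For finite-dimensional graded spaces $F$ and $Y$, define $V=V(F,Y)$ by recursion on the degree, starting from zero spaces below the lowest degree of $F$ and~$Y$:
\begin{align*}
V'_n&=\Bigl(\bigoplus_{i\ge0}B_i\mathbin{\widehat\otimes}(F_{n-i}\oplus_1V''_{n-i-1})\Bigr)_{\ell_1},\\
V''_n&=\Bigl(\bigoplus_{j\ge0}\B(B_j,\,Y_{n-j}\oplus_\infty V'_{n-j-1})\Bigr)_{\ell_\infty}.
\end{align*}
We regard $f\in V''$ as a linear map on $\bigoplus_jB_j$, and define
\[
x'(z\otimes u)=xz\otimes u,\qquad(y''f)(z)=f(yz),\qquad s_+f=1\otimes f,
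\]
and $f(1)=(\ev f,s_-f)\in Y\oplus V'$. Then $V$ is a representation, and $f(y)=(\ev y''f,s_-y''f)$.

On $V$ there are contractions $R_1,R_2,R_3$ of degree $-1$ and $S_1,S_2,S_3$ of degree $+1$ such that
\begin{align}
I&=1''+R_1a'+R_2b'=1'+R_3s_+,\label{left}\\
I&=1'+a''S_1+b''S_2=1''+s_-S_3.\label{right}
\end{align}
Indeed, take $R_1=\rho_a\otimes I$ and $R_2=\rho_b\otimes I$, and let $R_3$ be the coordinate map onto $1\otimes V''\cong V''$. Take $S_1f=f\circ\rho_a$ and $S_2f=f\circ\rho_b$, and let $S_3v$ be the map which sends $1$ to $(0,v)$ and vanishes on each $B_j$ with $j\ge1$. These identities pass to shifts and sums. We do not claim that the $R_i$ and $S_i$ commute with morphisms.

\begin{lemma}\label{univ}
Let $V=V(F,Y)$ and $U=V(\tilde F,\tilde Y)$. Let $\alpha\colon F\to U'$ and $\kappa\colon V''\to\tilde Y$ be operators of the same degree. Then there is a morphism $\theta\colon V\to U$ satisfying
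\[
\theta(x\otimes(u,f))=x'(\alpha u+s_+\theta f),\qquad(\theta f)(y)=(\kappa y''f,\ \theta s_-y''f).
\]
\end{lemma}
\begin{proof}
The formulae define $\theta$ by recursion on the degree, and show that it commutes with $x'$, $y''$ and $s_\pm$. Since $V'$ is built from $\ell_1$-sums and $U''$ from $\ell_\infty$-sums, induction gives $\|\theta\|\le\max(\|\alpha\|,\|\kappa\|)$.
\end{proof}

Put $W=V(\{0\},\C)$, with $\C$ in degree $0$. For $D\in\N_0$, put $V^D=V(F^D,\{0\})$, where $F^D=\C u_0\oplus B_0\oplus\dots\oplus B_D$, the unit vector $u_0$ has degree $0$, and $B_j$ has degree $-j-1$. Define $f_D\in(V^D)''_0$ by $f_D(y)=1\otimes y$ for $y\in B_j$ with $j\le D$, and $f_D(B_j)=\{0\}$ for $j>D$. Set $g_D=(1\otimes u_0,f_D)$, a vector of degree $0$ and norm~$2$.

The monomials with $\deg y>D$ annihilate $g_D$. The others send it to
\[
x\otimes u_0,\qquad y''f_D,\qquad x\otimes y''f_D,\qquad x\otimes y,
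\]
respectively. For $y\in B_j$ with $j\le D$ we have $\|y''f_D\|=\|y\|$, by evaluation at~$1$. Hence, in each degree, the displayed vectors are isometrically equivalent to an $\ell_1$-basis. Let $G^D$ be their linear span, and let $G''$ be the span of the vectors $y''f_D$.

\begin{lemma}\label{yoneda}
\begin{enumerate}
\item[(i)] Let $v$ be a homogeneous vector in $W$ or in some $V^{D_0}$. For all large $D$, a morphism from $V^D$ sends $g_D$ to~$v$.
\item[(ii)] There are countably many morphisms $V^D\to W$ which annihilate $g_D$ and whose common kernel is contained in $G^D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). Write $v=(v',v'')$, and take $D$ so large that $y''v''=0$ for $y\in B_j$ with $j>D$. Put $\alpha u_0=v'$, and $\alpha y=s_-y''v''$ for $y\in B_j$ with $j\le D$. The vectors $y''f_D$ with $\deg y\le D$ are linearly independent, so we can choose $\kappa$, vanishing in all but finitely many degrees, with $\kappa y''f_D=\ev y''v''$. Apply Lemma~\ref{univ}.

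(ii). Take $\alpha=0$, and let $\kappa$ be a functional on a single degree of $(V^D)''$ which vanishes on $G''$. The resulting morphism $\theta$ annihilates $g_D$, and $\ev\theta f=\kappa f$. Countably many such $\kappa$ have common kernel $G''$. If $(\sum_xx\otimes(u_x,f_x),f)$ lies in the kernel of every corresponding $\theta$, the sum being over the standard unit vectors $x$, then $f$ and every $f_x$ belong to $G''$. Hence this vector belongs to $G^D$.
\end{proof}

Let $\V$ consist of the finite sums of shifts of $W$ and the spaces $V^D$. We take as arrows the morphisms in Lemma~\ref{yoneda}(ii), those in Lemma~\ref{yoneda}(i) for $v$ in fixed homogeneous bases, and the further morphisms that the definition of a system requires. Let $\A$ be the algebra associated with this system. The next proof is a form of Yoneda's lemma.

\begin{proposition}\label{ident}
The monomials form a basis of $\A$ equivalent to the unit vector basis of $\ell_1$.
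\end{proposition}
\begin{proof}
Every monomial is a natural family of norm at most $1$. Conversely, let $\Theta\in\A_k$. By Lemma~\ref{yoneda}(ii), $\Theta g_D\in G^D$. Hence $\Theta g_D=t^Dg_D$ for a unique linear combination $t^D$ of monomials of degree $k$ with $\deg y\le D$, and the coefficients of $t^D$ have $\ell_1$-norm $\|\Theta g_D\|\le2\|\Theta\|$.

By Lemma~\ref{yoneda}(i) and linearity, each vector $v$ in $W$ or $V^{D_0}$ satisfies $\Theta v=t^Dv$ for all large $D$. Taking $v=g_{D_0}$, we see that $t^{D_0}$ is a truncation of $t^D$ for all large $D$. Thus the $t^D$ are the truncations of a single series $t$, whose coefficients have $\ell_1$-norm at most $2\|\Theta\|$. We have $\Theta=t$ on $W$ and on each $V^D$, and hence on their shifts and sums. The same calculation shows that $t$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be the space which Theorem~\ref{real} associates with our system. Each $Z_n$ is formed from one-dimensional spaces by $\ell_1$- and $\ell_\infty$-sums, so it has a $1$-unconditional basis. Hence $X$ has a shrinking Schauder basis, and $\B(X)=\A\oplus\K(X)$ is separable.

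The monomials involving $s_\pm$ span a closed ideal of $\A$ with square zero, and the quotient is $B\oplus B^{\mathrm{op}}$. By Theorem~\ref{thmB}(i), $\A/\operatorname{rad}\A\cong\C\oplus\C$. The two characters are the coefficients of $1'$ and $1''$. Let $\M'$ and $\M''$ be the kernels of the corresponding characters of $\B(X)$. We claim that these ideals have the following generators.
\[
\begin{array}{c|c|c}
&\text{as a left ideal}&\text{as a right ideal}\\\hline
\M'&1'',\ a',\ b'&1'',\ a'+s_+,\ b'+s_-\\
\M''&1',\ a''+s_+,\ b''+s_-&1',\ a'',\ b''
\end{array}
\]
The listed operators belong to the respective ideals. Multiplication by $1'$ and $1''$ on the appropriate side separates the two terms of each sum. By Theorem~\ref{thmB}(ii) and Proposition~\ref{ident}, each triple therefore generates all the elements of $\A$ in the ideal concerned. It remains to generate the compact operators.

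Suppose first that $K=P_{\le q}KP_{\le q}$. The identities~\eqref{left} and~\eqref{right} hold coordinatewise on $Z$. Since $i_qe=P_{\le q}$, it follows from~\eqref{left} that
\[
K=K1''+(Ki_qR_1e)a'+(Ki_qR_2e)b'=K1'+(Ki_qR_3e)s_+ .
\]
By the uniqueness in Theorem~\ref{real}(ii), $i_q$ commutes with $1'$ and $1''$, and $i_q\Theta=\Theta i_{q+1}$ for each $\Theta\in\A_{-1}$. Applying~\eqref{right} to $K=i_qeK$, we obtain
\[
K=1'K+a''(i_{q+1}S_1eK)+b''(i_{q+1}S_2eK)=1''K+s_-(i_{q+1}S_3eK).
\]
All the coefficients have norm at most $2\|K\|$. As the decomposition is shrinking, every compact operator is the sum of an absolutely convergent series of such operators $K$. Summing the coefficients proves the claim.

Now put $E=X\oplus X$, so that $\B(E)=M_2(\B(X))$. By Lemma~\ref{dich}, we need only consider the maximal one-sided ideals containing $\K(E)$. These correspond to the maximal one-sided ideals of
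\[
M_2(\A)/\operatorname{rad}M_2(\A)\cong M_2(\C)\oplus M_2(\C).
\]
After conjugation by an invertible scalar matrix, such a left ideal consists of the matrices whose first column has entries in $\M$, where $\M$ is $\M'$ or $\M''$. If $T_1,T_2,T_3$ generate $\M$ as a left ideal, then this ideal of $\B(E)$ is generated by
\[
\begin{pmatrix}T_1&0\\T_2&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}T_3&0\\0&I\end{pmatrix}.
\]
For right ideals, exchange rows and columns.
\end{proof}

\begin{remark}\label{last}
The maximal left ideal of $\B(E)$ associated with $\M'$ is not singly generated. If it were, the left $\B(X)$-module $\M'\oplus\B(X)$ would have two generators. However, the coefficients of $a'$ and $b'$ in the first summand and of $1'$ in the second map this module onto $\C^3$, on which $\B(X)$ acts by a character. Thus the bound in Theorem~\ref{main} is exact for our space. We have not decided whether there is an infinite-dimensional Banach space $E$ for which every maximal left ideal of $\B(E)$ is singly generated.
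\end{remark}

\end{document}
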